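\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pD}{{}^pD}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\title{A Katz--Sarnak density theorem with large support for cusp forms on $GL_r$ over $\mathbb{F}_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
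\begin{document}

\begin{abstract}
I study the low-lying zeros of the $L$-functions of cusp forms on $GL_r$ over $\F_q(t)$ which have level $\Gamma_1(N)$ and are Steinberg at $0$ and $\infty$, with $r$ and $q$ fixed and the degree of the prime $N$ growing. Their one-level density is the one predicted by Katz and Sarnak for Fourier support up to a constant times $\log q$, so all but a proportion $O_r(1/\log q)$ of the central values are nonzero. This gives, in every rank, a counterpart of Sawin's theorem on Dirichlet characters.
\end{abstract}
\maketitle

\section{Introduction}
Katz and Sarnak \cite{KS} conjectured that the low-lying zeros in a family of $L$-functions follow the laws of a classical compact group. Over function fields they proved this for many families by first sending the size $q$ of the constant field to infinity. For fixed $q$, Sawin \cite{S1} proved the conjectured one-level density of Dirichlet $L$-functions for test functions of any prescribed Fourier support, once $q$ is large in terms of the support. For quadratic characters, cancellation in arbitrarily long ranges comes from homological stability \cite{BDPW,MPPRW,Wa}. These are families on $GL_1$. One would like to have the same for the cusp forms of growing level on $GL_r$, and with it the nonvanishing of nearly all their central values.

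The known results for such families have bounded support. Over $\mathbb{Q}$ and under GRH, Iwaniec--Luo--Sarnak \cite{ILS} reach $(-2,2)$ for $\Gamma_0(N)$. Paul \cite{Pa} reaches $(-8/3,8/3)$ for $\Gamma_1(N)$, which gives $62.5\%$ nonvanishing. Shin--Templier \cite{ST} treat general groups with small support. For other work on nonvanishing in the level aspect see \cite{Dj} for $\Gamma_1(N)$ and \cite{WW} for $GL_3$.

Here I obtain arbitrarily large support in every rank, over $\F_q(t)$ with $q$ large but fixed. There is no condition on the characteristic. Let $r\geq 2$, $A=\F_q[t]$ and $F=\F_q(t)$, and let $N\in A$ be a monic prime of degree $d\geq 3$. Let $\cF$ be the set of cuspidal automorphic representations $\pi$ of $GL_r(\mathbb{A}_F)$ such that:
\begin{itemize}
\item $\pi_\infty$ is the Steinberg representation, and $\pi_t$ is an unramified twist of the Steinberg representation;
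\item $\pi_N$ has conductor exponent $1$;
\item $\pi$ is unramified at all other places.
\end{itemize}
The central character is allowed to vary. For $r=2$ these are the $t$-new forms of the Drinfeld modular curve of level $\Gamma_1(N)\cap\Gamma_0(t)$. Write $\langle\,\cdot\,\rangle$ for the unweighted average over $\cF$. By the theorems of Lafforgue and Deligne, one has
\begin{equation*}
L(s,\pi)=\det(1-q^{1/2-s}\Theta_\pi),\qquad \Theta_\pi\in U(d-2).
\end{equation*}
Write the zeros as $1/2+i\gamma_\pi$, and put $\widehat\psi(y)=\int\psi(x)e^{-2\pi ixy}dx$. The main result is:
\begin{theorem}\label{density}
There is a constant $c_r>0$, depending only on $r$, with the following property. For every $q$ and every Schwartz function $\psi$ with $\widehat\psi$ supported in $[-c_r\log q,\,c_r\log q]$, one has
\begin{equation*}
\Big\langle\sum_{\gamma_\pi}\psi\Big(\frac{(d-2)\log q}{2\pi}\,\gamma_\pi\Big)\Big\rangle=\int_{\mathbb{R}}\psi(x)\,dx+O_{r,q,\psi}\Big(\frac1d\Big).
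\end{equation*}
\end{theorem}

The right hand side is the prediction for unitary symmetry. For central values one gets:
\begin{theorem}\label{nonvanishing}
With the same constant,
\begin{equation*}
\big\langle\ord_{s=1/2}L(s,\pi)\big\rangle\leq\frac{1}{c_r\log q}+O_{r,q}\Big(\frac1d\Big).
\end{equation*}
In particular, fix $\varepsilon>0$ and $q>\exp(1/(c_r\varepsilon))$. Then for every prime $N$ of large enough degree, $L(1/2,\pi)\neq0$ for at least $(1-\varepsilon)|\cF|$ of the $\pi\in\cF$.
\end{theorem}

Both theorems come from an estimate for traces of high powers of $\Theta_\pi$.
\begin{theorem}\label{traces}
There is a constant $C_r>1$, depending only on $r$, such that
\begin{equation*}
\big|\langle\tr\Theta_\pi^n\rangle\big|\leq
\begin{cases}
2q^{-n/2}+2q^{-r(d-1)/2}&\text{if }1\leq n<d,\\
C_r^{\,n}\,q^{r-d/6}&\text{if }n\geq d.
\end{cases}
\end{equation*}
\end{theorem}

For $n<d$ the geometric side of the trace formula is empty. The content is the case $n\geq d$, where the Riemann hypothesis alone gives only the bound $d-2$.

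The plan is as follows. Section 2 realizes $\cF$ by functions on a finite set. In Section 3 I twist the trace of a Hecke operator by an element $g\in GL_r(A/N)$. The Riemann hypothesis shows that the twisted trace is small in mean square over $g$, and the problem is to pass to the single value $g=1$. In the manner of Yun--Zhang \cite{YZ}, the twisted trace counts points on a moduli space of maps of vector bundles, so it is the trace function of a complex on the group. Section 4 is the heart of the paper. It exhibits a large space of cotangent directions at $g=1$ for which there are only finitely many critical points. The space is chosen so that the associated Higgs fields lie in one commutative subfield, which reduces the critical equations to rank one. Section 5 turns this finiteness into a pointwise bound, and Section 6 deduces the theorems.

Several ideas are borrowed. Comparing a special fiber with a general one by vanishing cycles is the method of Katz's appendix to \cite{Ho} and of \cite{S1}. Higgs fields are used to describe the singular support of Hecke sheaves by Laumon \cite{Lau} and by Sawin \cite{S2}. Reading weights from a mean square follows Katz \cite{Ka}. The deformations in Section 4 are a form of the dressing transformations of integrable systems.

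The support in Theorem \ref{density} is finite for each $q$, so the full density conjecture for a given $q$ remains open. The two Steinberg places are there to remove the continuous spectrum. The average over central characters is used in an essential way, and the proof says nothing about the self-dual family of level $\Gamma_0(N)$.

\section{The automorphic side set up}
This section translates $\cF$ and its Hecke operators into the arithmetic of skew polynomials.

\subsection{Review of skew polynomials}
Let $R=\F_{q^r}\{\tau\}$, with $\tau a=a^q\tau$. Its center is $A$, where $t=\tau^r$. It is a maximal order in a division algebra $D$ of degree $r$ over $F$, which stays a division algebra at $t$ and $\infty$ and splits elsewhere. The ring $R$ is left and right Euclidean, and $R^\times=\F_{q^r}^\times$. The degree of an element of $R$ always means its degree in $\tau$. It equals the degree in $t$ of its reduced norm. Write $R_{\leq n}$ and $R_{<n}$ for the obvious subspaces, and fix an isomorphism $R/NR\cong M_r(A/N)$.

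Let $k=\overline{\F}_q$. One has
\begin{equation*}
R_k=R\otimes_{\F_q}k=\bigoplus_{i\geq0}\mathfrak{d}\,\tau^i\subset M_r(k[t]),
\end{equation*}
where $\mathfrak d$ is the algebra of constant diagonal matrices, and $\tau$ is a cyclic permutation matrix with one entry $1$ replaced by $t$. The reduced norm becomes the determinant, and $R_k[1/t]=M_r(k[t,1/t])$. For $\beta\in R_k$, the polynomials $\det\beta$ and $\tr\beta$ have degree at most $\deg\beta$ and $(\deg\beta)/r$. The constant term of $\tr\beta$ depends only on $\beta$ modulo $\tau$.

If $e\equiv1\pmod{rd}$, then $R\otimes\F_{q^e}$ is the ring $R$ for the field $\F_{q^e}$, and $N$ stays prime. So whatever is proved over $\F_q$ also applies over these extensions.

\subsection{The family as functions on a finite set}
Let $U=(A/N)^r\setminus\{0\}$. The group $R^\times$ acts freely on $U$, since $a-1$ is a unit for $a\neq 1$ in $R^\times$.
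\begin{proposition}\label{basis}
The space $\mathbb{C}[U]^{R^\times}$ has an orthogonal basis of Hecke eigenfunctions, consisting of the constant function and one function $f_\pi$ for each $\pi\in\cF$. In particular $|\cF|=q^r+q^{2r}+\dots+q^{r(d-1)}$.
\end{proposition}
Let $K_1\subset\widehat R^\times$ be the stabilizer of a point of $U$. Every right ideal of $R$ is principal, so
\begin{equation*}
D^\times\backslash D^\times(\mathbb{A}_F)/K_1D_\infty^\times=R^\times\backslash U.
\end{equation*}
The only character of $D^\times(\mathbb{A}_F)$ occurring here is the trivial one, because $\Nrd K_1=\widehat A^\times$. No other representation is unramified at $N$, because the double quotient by $\widehat R^\times$ is a point.

Now apply the Jacquet--Langlands correspondence and the multiplicity one theorem of \cite{BR}. At $t$ and $\infty$, the only unitary representations of $GL_r$ which transfer to characters are characters and twists of Steinberg. A discrete automorphic representation with a one-dimensional local component is one-dimensional, and one with a Steinberg component is cuspidal. So the nontrivial representations that occur correspond exactly to $\cF$. Each has a line of $K_1$-invariants by \cite{JPSS}. $\square$

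By \cite[Chapters VI, VII]{Laf}, each $\pi\in\cF$ is tempered and corresponds, compatibly at all places, to a local system $\sigma_\pi$ of rank $r$ and weight $0$ on $\operatorname{Spec}A[1/tN]$. This local system is tame. Its monodromy at $\infty$ is regular unipotent, and it is geometrically semisimple by purity, so it is geometrically irreducible. Its conductor has degree $d+2(r-1)$. Together with \cite{De}, this gives the matrix $\Theta_\pi\in U(d-2)$ of the introduction.

For a prime $P\nmid tN$ let $\alpha_P$ be the Satake parameter of $\pi$. Put $T=q^{-s}$ and
\begin{equation*}
L^*(s,\pi)=\prod_{P\nmid tN}\det(1-\alpha_PT^{\deg P})^{-1}=\sum_{a\geq0}A_a(\pi)T^a=\exp\Big(\sum_{n\geq1}\Psi_n(\pi)\frac{T^n}{n}\Big).
\end{equation*}
This is a polynomial in $T$ of degree at most $rd$, whose inverse roots have absolute value at most $q^{1/2}$. Comparing it with $L(s,\pi)$, one gets
\begin{equation}\label{explicit}
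|A_a(\pi)|\leq2^{rd}q^{a/2},\qquad
\big|q^{n/2}\tr\Theta_\pi^n+\Psi_n(\pi)\big|\leq2+(r-1)d\cdot 1_{d\mid n}.
\end{equation}

\subsection{The Hecke operators}
Let $R_a^\circ$ be the set of $\phi\in R$ of degree $a$ with $\Nrd\phi$ prime to $tN$. Define an operator on $\mathbb{C}[U]$ by
\begin{equation*}
(\cT_af)(u)=\frac1{|R^\times|}\sum_{\phi\in R_a^\circ}f(\phi u).
\end{equation*}
It kills the orthogonal complement of the $R^\times$-invariants. On the invariants it is the sum of the integral double cosets of degree $a$ away from $tN$. Label the $f_\pi$ by contragredients if necessary. Then Tamagawa's identity \cite{Ta} gives
\begin{equation}\label{eigen}
\cT_af_\pi=q^{a(r-1)/2}A_a(\pi)f_\pi.
\end{equation}
Similarly the part of the sum with $\Nrd\phi\in\F_q^\times P$ acts by $|P|^{(r-1)/2}\tr\alpha_P$, where $|P|=q^{\deg P}$. For the constant function one replaces $|P|^{(r-1)/2}\alpha_P$ by $\operatorname{diag}(1,|P|,\dots,|P|^{r-1})$. So the eigenvalue of $\cT_a$ on constants is the coefficient of $T^a$ in
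\begin{equation}\label{constant}
\prod_{i=0}^{r-1}\frac{(1-q^iT)(1-q^{id}T^d)}{1-q^{i+1}T}.
\end{equation}
It is a polynomial in $q$, and it equals $|R^\circ_a|/|R^\times|\leq q^{ra}$.

\begin{lemma}\label{short}
If $1\leq a_1+\dots+a_l<d$, then $\cT_{a_1}\cdots\cT_{a_l}$ has trace zero.
\end{lemma}
Suppose $\deg\phi\geq1$ and $\phi u=u$ for some $u\in U$. Then $N$ divides $\Nrd(\phi-1)$, a nonzero polynomial of degree $\deg\phi$. So $\deg\phi\geq d$. $\square$

I also need to separate the primes from their powers. Let $\Pi_n(\pi)=n\sum\tr\alpha_P$, the sum being over the primes $P\nmid tN$ of degree $n$.
\begin{lemma}\label{powers}
For $n\geq d$ one has $\big\langle|\Psi_n-\Pi_n|\big\rangle\ll_r d\,q^{n/2+r-d/6}$.
\end{lemma}
The difference is the sum of $\deg P\cdot\tr\alpha_P^{i}$ over $i\deg P=n$ with $i\geq2$. The odd $i$ contribute at most $2rq^{n/3}$. The even $i$ contribute at most $rq^{n/2}$. Their contribution is the sum of the trace function of $\operatorname{Sym}^2\sigma_\pi-\wedge^2\sigma_\pi$ over the $\F_{q^{n/2}}$-points of $\operatorname{Spec}A[1/tN]$.

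Let $\omega$ be the character by which $(A/N)^\times$ acts on $f_\pi$. If $\omega^2\neq1$, then $\sigma_\pi$ is not geometrically self-dual. In that case $\sigma_\pi^{\otimes2}$ has only an $H^1_c$, of dimension $r^2d$, and the even $i$ contribute at most $r^2dq^{n/4}$. Each $\omega$-eigenspace of $\mathbb{C}[U]$ has dimension at most $2q^{(r-1)d}$. So the $\pi$ with $\omega^2=1$ form a proportion at most $4q^{r-d}$ of $\cF$. $\square$

\section{The moduli space for the twisted trace}
Fix positive integers $a_1,\dots,a_l$ with sum $n\geq d$, and put $\cT=\cT_{a_l}\cdots\cT_{a_1}$.

\subsection{The moduli space $\cM$}
Let $B$ and $Y$ be the Weil restrictions of $GL_r$ and $\mathbb{P}^{r-1}$ from $A/N$ to $\F_q$. Over $k$ their points are tuples $g=(g_\nu)$ and $y=(y_\nu)$ of matrices and lines, indexed by the $d$ roots $\nu$ of $N$. Let $X=\mathbb{P}(R_{\leq n}\oplus\F_q)$, with points $[\phi:z]$. Let $X^\circ\subset X$ be the open set where $z\neq0$ and $\Nrd\phi$ has degree $n$ and is prime to $tN$. Put
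\begin{equation*}
b=\dim B=r^2d,\qquad m=\dim X+b-d=r(n+1)+b-d.
\end{equation*}
\begin{definition}
Let $\cM$ be the $\F_q$-scheme whose $S$-points consist of:
\begin{itemize}
\item points $[\phi:z]\in X^\circ(S)$, $g\in B(S)$ and $y\in Y(S)$ such that $\phi\bmod N$ and $zg$ have the same restriction to the line $y$;
\item a chain of right ideals $R_S=I_0\supset I_1\supset\dots\supset I_l=\phi R_S$ with $I_{i-1}/I_i$ locally free of rank $ra_i$ over $S$.
\end{itemize}
Let $\cG^\sharp$, $\cG$ and $\cK$ be the derived direct images with compact supports of $\Ql$ from $\cM$ to $X\times B\times Y$, to $X\times B$ and to $B$.
\end{definition}
Here $\ell\nmid q$, and I fix an isomorphism $\Ql\cong\mathbb{C}$. By Morita equivalence, a chain as above over $k$ is a flag of $k[t]$-submodules, with graded pieces of lengths $a_i$, in
\begin{equation*}
M(\phi)=k[t]^r/\phi\,k[t]^r.
\end{equation*}

\subsection{The mean square of the twisted trace}
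The trace function $K(g)$ of $\cK$ counts the rational points of $\cM$ over $g$. Normalize $z=1$. Every rational chain comes from exactly $|R^\times|^{l-1}$ factorizations $\phi=\phi_1\cdots\phi_l$, and every line contains $q^d-1$ points of $U$. So, with $(\rho(g)f)(u)=f(g^{-1}u)$,
\begin{equation*}
K(g)=\frac{q^r-1}{q^d-1}\tr\big(\cT\rho(g)\mid\mathbb{C}[U]\big).
\end{equation*}
Let $\kappa(q)$ be the contribution of the constant function. It does not depend on $g$, and it is a rational function of $q$ by \eqref{constant}. By \eqref{eigen},
\begin{equation}\label{atone}
K(1)-\kappa(q)=\frac{q^r-1}{q^d-1}\,q^{n(r-1)/2}\sum_{\pi\in\cF}A_{a_1}(\pi)\cdots A_{a_l}(\pi).
\end{equation}
\begin{proposition}\label{meansquare}
One has $\sum_{g\in B(\F_q)}|K(g)-\kappa(q)|^2\ll q^m$, with a constant independent of $q$.
\end{proposition}
The space $\mathbb{C}[U]$ splits into $q^d-1$ eigenspaces of the center of $GL_r(A/N)$, and the constants split off from one of them. The group has $q^d$ orbits on $U\times U$, so these $q^d$ summands are irreducible and distinct. Those other than the constants have dimension at least $q^{(r-1)d}$. The operator $\cT$ comes from the group algebra, so it preserves each summand.

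By Proposition \ref{basis}, \eqref{explicit} and \eqref{eigen}, the squared Hilbert--Schmidt norm of $\cT$ on the complement of the constants is $\ll q^{r(d-1)}q^{rn}$. Schur orthogonality now bounds the sum by a constant times
\begin{equation*}
q^{2r-2d}\cdot q^{b-(r-1)d}\cdot q^{r(d-1)+rn}=q^m.\qquad\square
\end{equation*}

\subsection{Dimension estimates}
Let $\phi\in R_{\leq n}\otimes k$ have nonzero determinant, and let $x\in k^\times$ be a root of $\det\phi$ of multiplicity $\mu$. On an \'etale neighbourhood of $\phi$ one has a coprime factorization $\det\phi=c\,c''$, where $c$ is monic and specializes to $(t-x)^\mu$. Accordingly $M(\phi)=M'\oplus M''$, and $M'$ is locally free of rank $\mu$ over the neighbourhood.
\begin{lemma}\label{smooth}
The action of $t$ on $M'$ defines a map to $[\mathfrak{gl}_\mu/GL_\mu]$ which is smooth at $\phi$. The map $X^\circ_k\to[\mathfrak{gl}_n/GL_n]$ defined by $M(\phi)$ is also smooth.
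\end{lemma}
The scheme of length $\mu$ quotients of $k[t]^r$ is open in a vector bundle over $[\mathfrak{gl}_\mu/GL_\mu]$. So it is enough to see that the map to this scheme has surjective differential. Put $\Lambda_0=k[t]_{(t-x)}$. The differential is the natural map from $R_{\leq n}\otimes k$ to $M_r(\Lambda_0)/\phi M_r(\Lambda_0)$.

Given $\eta\in M_r(\Lambda_0)$, choose $\beta\in R_{<r\mu}\otimes k$ such that $\phi^{-1}\eta-\beta/(t-x)^\mu$ is regular at $x$. This is possible because $R_{<r\mu}\otimes k$ maps isomorphically to $M_r(k[t]/(t-x)^\mu)$. Then $\phi\beta/(t-x)^\mu$ lies in $R_{\leq n}\otimes k$ and has the same class as $\eta$. Its class at every other root of $\det\phi$ is zero, which gives the second statement. $\square$

The Grothendieck--Springer maps of $\mathfrak{gl}_\mu$ are small and have smooth source. So the schemes of flags of submodules of $M'$ are smooth over $k$ near $\phi$. One also gets:
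\begin{proposition}\label{amplitude}
One has $\cG\in\pD^{\leq m}$. The stalks of $\cG$ lie in degrees $\leq(r-1)(n+2d)$.
\end{proposition}
Extension by zero preserves $\pD^{\leq m}$, so one can work on $X^\circ\times B$, with $z=1$. Replace the coordinate $g$ by $\gamma=g^{-1}(\phi\bmod N)$. Then $\cG$ becomes an external product.

The first factor comes from the flags. It lies in $\pD^{\leq\dim X}$ by Lemma \ref{smooth}. The other $d$ factors come from the map $\{(\gamma,y):\gamma|_y=1\}\to GL_r$. Its fiber is $\mathbb{P}^{i-1}$ over a locus of codimension $i^2$, and $2(i-1)\leq i^2-1$. So each of these factors lies in $\pD^{\leq r^2-1}$. This proves the first statement.

A nilpotent matrix of Jordan type $\lambda_1\geq\dots\geq\lambda_r$ has a Springer fiber of dimension $\sum(i-1)\lambda_i\leq(r-1)|\lambda|/2$. Since $M(\phi)$ has $r$ generators, the fibers of $\cM\to X\times B$ have dimension at most $(r-1)n/2+(r-1)d$. $\square$

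\section{Going towards the critical points}
Everything in this section takes place over $k$.

\subsection{Review of the singular support}
The singular support is due to Beilinson \cite{Be}, and to Barrett \cite{Ba} for $\ell$-adic coefficients. For a constructible complex $\mathcal A$ on a smooth variety $Z$, it is a closed cone $SS(\mathcal A)\subset T^*Z$ with the following properties.
\begin{enumerate}
\item[(S1)] If a smooth map $Z\to Z'$ to a smooth variety pulls no nonzero covector back into $SS(\mathcal A)$ at a point, then it is universally locally acyclic for $\mathcal A$ near that point.
\item[(S2)] Let $C$ be a closed cone containing the zero section. Suppose that every function on an open subset of $Z$ whose differential avoids $C$ has no vanishing cycles for $\mathcal A$. Then $SS(\mathcal A)\subset C$.
\item[(S3)] $SS(\mathcal A)$ is the union of the singular supports of the simple perverse constituents of $\mathcal A$.
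\item[(S4)] $SS$ commutes with smooth pull back. If $p$ is a proper map of smooth varieties, every covector in $SS(Rp_*\mathcal A)$ pulls back into $SS(\mathcal A)$ at some point of the fiber.
\end{enumerate}

By a \emph{deformation preserving $\mathcal A$} at $v\in Z$, I mean a map $a$ to $Z$ from an \'etale neighbourhood of $(v,0)$ in $Z\times\mathbb{A}^1_s$, which agrees with the projection $pr$ on $s=0$ and satisfies $a^*\mathcal A\cong pr^*\mathcal A$. A dot denotes $\partial/\partial s$ at $(v,0)$.
\begin{lemma}\label{deform}
Every covector in $SS(\mathcal A)$ at $v$ kills $\dot a$.
\end{lemma}
The map $a$ is smooth at $(v,0)$. By (S4), for such a covector $\xi$ there is a $\xi'$ with $pr^*\xi=a^*\xi'$. Restricting to $s=0$ gives $\xi'=\xi$. Now evaluate on $\partial/\partial s$. $\square$

\subsection{A space of good directions}
Choose a monic polynomial $\chi\in k[T]$ of degree $r$ such that $\chi-\nu$ is separable for every root $\nu$ of $N$. One can take $T^r$ if $r\neq0$ in $k$, and $T^r+T$ otherwise. Let
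\begin{equation*}
w=\tau+\operatorname{diag}(\text{roots of }\chi)\in R_k.
\end{equation*}
Its characteristic polynomial is $\chi(T)-t$. So $t=\chi(w)$, and $k(w)$ is a maximal subfield of $M_r(k(t))$. Since $k[w]$ is integrally closed, $R_k\cap k(w)=k[w]$. On this ring the degree in $w$ equals the degree in $\tau$.

Identify $T_1^*B$ with $\prod_\nu M_r(k)$ by the trace pairing. The matrix $w(\nu)$ has distinct eigenvalues. Use an ordered eigenbasis of it to write matrices in the factor $\nu$.
\begin{definition}
Let $W\subset T_1^*B$ be the space of tuples $\theta=(\theta_\nu)$ such that
\begin{equation*}
\sum_{i-i'=h}(\theta_\nu)_{ii'}=0\qquad\text{for all }\nu\text{ and all }h\neq0.
\end{equation*}
Its dimension is $j=b-(2r-2)d$.
\end{definition}
\begin{lemma}\label{rankone}
If $\theta\in W$ and $\theta_\nu$ has rank one, then $\theta_\nu$ is a multiple of a spectral projector of $w(\nu)$.
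\end{lemma}
Write $(\theta_\nu)_{ii'}=v_iv'_{i'}$. The conditions say that the nonzero Laurent polynomial $(\sum v_iT^i)(\sum v'_iT^{-i})$ is constant. So both factors are monomials, with the same index. $\square$

The goal of this section is the following.
\begin{proposition}\label{finite}
There are only finitely many points $[\phi:z]\in X$ such that $SS(\cG)$ contains a covector $(0,\theta)$ at $([\phi:z],1)$ with $0\neq\theta\in W$.
\end{proposition}

Fix such a point and such a $\theta$. By (S4), I can replace $X$ by its punctured affine cone, and there is a $y\in Y$ with
\begin{equation}\label{critical}
(0,\theta,0)\in SS(\cG^\sharp)\quad\text{at }((\phi,z),1,y).
\end{equation}
So every deformation preserving $\cG^\sharp$ at this point satisfies $\sum_\nu\tr(\theta_\nu\dot g_\nu)=0$. The point may lie outside $X^\circ$, and at this stage $\det\phi$ could be zero.

\subsection{The Higgs field}
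First deform $g_\nu$ to $g_\nu+s\,v\otimes\lambda$, where $v\in k^r$, and $\lambda$ is a linear form which depends regularly on $y_\nu$ and vanishes on it. This preserves $\cG^\sharp$, so $\lambda(\theta_\nu v)=0$. Hence the image of $\theta_\nu$ lies in $y_\nu$.

Let $I\neq\varnothing$ be the set of $\nu$ with $\theta_\nu\neq0$. By Lemma \ref{rankone}, for $\nu\in I$ the line $y_\nu$ is an eigenline of $w(\nu)$. Call its eigenvalue $Q_\nu$. The residue of $(w-Q_\nu)^{-1}dt$ at $t=\nu$ is $\chi'(Q_\nu)$ times the spectral projector onto $y_\nu$. So there are constants $c_\nu\in k^\times$ such that
\begin{equation*}
H=\sum_{\nu\in I}\frac{c_\nu}{w-Q_\nu}\in k(w)\qquad\text{satisfies}\qquad\Res_{t=\nu}H\frac{dt}t=\theta_\nu\quad\text{for all }\nu.
\end{equation*}
The function $H$ generates $k(w)$ over $k(t)$. Indeed the $w$-line is unramified over $\nu\in I$, and $H$ has exactly one pole above $\nu$, which is impossible for an element of a smaller intermediate field.

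\begin{lemma}\label{residue}
Let $x\in k^\times$ and $\xi=\beta/(t-x)^\mu$ with $\beta\in R_{<r\mu}\otimes k$. Then
\begin{equation*}
\sum_{\nu\neq x}\tr(\theta_\nu\xi(\nu))=-\Res_{t=x}\tr(H\xi)\frac{dt}t.
\end{equation*}
\end{lemma}
One has $(w-Q_\nu)^{-1}\in(t-\nu)^{-1}R_{<r}\otimes k$. So $H$ has a well defined class $H_0\in\mathfrak d$ modulo $\tau$. It also follows that $\tr(H\xi)$, and $\tr(Ha)$ for $a\in\mathfrak d$, vanish at $\infty$.

Multiplying both $\phi$ and $g$ on the left by $1+sa$ preserves $\cG^\sharp$. So $\sum_\nu\tr(\theta_\nu a)=0$. The residue theorem for $\tr(Ha)\,dt/t$ then gives $\tr(H_0a)=0$ for all $a\in\mathfrak d$, that is, $H_0=0$. Therefore $\tr(H\xi)\,dt/t$ is regular at $0$ as well as at $\infty$. Apply the residue theorem to it. $\square$

\subsection{A division lemma}
The remaining deformations are defined near one value of $t$ and then made polynomial. Let $O$ be a noetherian henselian local $k$-algebra with maximal ideal $\mathfrak m$ and residue field $k$. Let $x\in k^\times$, and put $\Lambda=O[t]_{(\mathfrak m,t-x)}$ and $R_O=R\otimes O$.

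If a matrix over $\Lambda$ has nonzero determinant modulo $\mathfrak m$, its cokernel is flat over $O$ by the local criterion and finite because $O$ is henselian. So it is free. Call a polynomial $c\in O[t]$ \emph{distinguished} if it is monic and congruent to a power of $t-x$. For such $c$ one has $R_O/cR_O=M_r(\Lambda/c)$, and therefore
\begin{equation}\label{glue}
c^{-1}R_O\cap M_r(\Lambda)=R_O.
\end{equation}
\begin{lemma}\label{division}
Every $\gamma\in M_r(\Lambda)$ with $\gamma\equiv(t-x)^\mu\pmod{\mathfrak m}$ factors uniquely as $\gamma=\beta\delta$, with $\beta\in t^\mu+R_{<r\mu}\otimes O$ and $\delta\in GL_r(\Lambda)$. Moreover $\det\beta$ is distinguished.
\end{lemma}
The free $O$-module $M_r(\Lambda)/\gamma M_r(\Lambda)$ reduces to $M_r(k[t]/(t-x)^\mu)$. So $R_{<r\mu}\otimes O$ maps isomorphically onto it. Hence exactly one $\beta$ of the stated form lies in $\gamma M_r(\Lambda)$. It reduces to $(t-x)^\mu$, so $\gamma^{-1}\beta$ reduces to $1$ and is invertible. Finally $\det\beta$ is monic of degree $r\mu$ and reduces to $(t-x)^{r\mu}$. $\square$

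Below, $O$ is the henselization of the space $Z\times\mathbb{A}^1_s$ on which a deformation is to be defined, with the factor $B\times Y$ left out. Whatever is constructed over $O$ spreads to an \'etale neighbourhood. I keep the letter $\phi$ for the universal element of $R_{\leq n}\otimes O$.

\subsection{Checking that $\phi$ commutes with the Higgs field}
\begin{proposition}\label{commute}
The element $\phi$ is a nonzero polynomial in $w$ of degree at most $n$. Its value at $w=Q_\nu$ is $z$ for every $\nu\in I$.
\end{proposition}
Take $x\in k^\times$ with $N(x)\neq0$, and $\eta\in M_r(k)$. Put
\begin{equation*}
\gamma_1=t-x+s\eta\phi,\qquad\gamma_2=t-x+s\phi\eta.
\end{equation*}
Then $\gamma_2\phi=\phi\gamma_1$ and $\det\gamma_1=\det\gamma_2$. Factor $\gamma_i=\beta_i\delta_i$ by Lemma \ref{division}. The distinguished polynomials $\det\beta_1$ and $\det\beta_2$ generate the same ideal of $\Lambda$, so they are equal. Define
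\begin{equation*}
\phi'=\beta_2^{-1}\phi\beta_1=\delta_2\phi\delta_1^{-1},\qquad z'=z,\qquad g'_\nu=\beta_2(\nu)^{-1}g_\nu\beta_1(\nu),\qquad y'_\nu=\beta_1(\nu)^{-1}y_\nu.
\end{equation*}
By \eqref{glue}, $\phi'\in R_O$. It has degree at most $n$, because the $\beta_i$ are monic of the same degree. At $s=0$ one has $\beta_i=t-x$, and the map is the identity.

This deformation preserves $\cG^\sharp$. It keeps the condition on $y$, and it keeps $X^\circ$ because $\det\phi'=\det\phi$. It remains to match the flags. The map $\beta_2\colon M(\phi')\to M(\phi)$ is an isomorphism away from the zeros of $\det\beta_2$, and $\delta_2^{-1}$ gives an isomorphism near these zeros. On the overlap the two differ by $\gamma_2$, which acts on $M(\phi)$ as the scalar $t-x$. So they induce the same bijection on submodules, and the two flag schemes are isomorphic.

Put $\xi=(\dot\beta_1-\dot\beta_2)/(t-x)$. Then $\dot g_\nu=\xi(\nu)$. Differentiating $\gamma_i=\beta_i\delta_i$ gives $\dot\beta_1(x)=\eta\phi(x)$ and $\dot\beta_2(x)=\phi(x)\eta$. So Lemmas \ref{deform} and \ref{residue} give
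\begin{equation*}
\tr\big(H(x)(\eta\phi(x)-\phi(x)\eta)\big)=0.
\end{equation*}
This holds for all $\eta$ and almost all $x$, so $\phi$ commutes with $H$. Since $H$ generates the maximal subfield $k(w)$, one gets $\phi\in k[w]$.

The point in \eqref{critical} lies in the support of $\cG^\sharp$, so $\phi(\nu)$ acts on $y_\nu$ by $z$. For $\nu\in I$ this is the statement about $Q_\nu$. In particular $\phi=0$ would force $z=0$, which is excluded. $\square$

\subsection{Locating the roots of $\phi$}
\begin{proposition}\label{roots}
Let $P\in k$ be a root of $\phi\in k[w]$ with $x=\chi(P)\neq0$. If $N(x)\neq0$, then $P$ is a zero of $H\in k(w)$. If $x\in I$, then $P\neq Q_x$.
\end{proposition}
By Proposition \ref{commute}, $\det\phi\neq0$. Use the decompositions $\det\phi=c\,c''$ and $M(\phi)=M'\oplus M''$ at $x$ from Section 3.3. A flag in $M(\phi)$ is a pair of flags in $M'$ and $M''$. So on an \'etale neighbourhood, $\cG^\sharp$ is a direct sum of complexes $Rp_*p^*\cG''$. Here $p$ is the proper projection from a smooth scheme $Fl$ of flags in $M'$, and $\cG''$ is defined like $\cG^\sharp$ but with flags in $M''$. By (S4), for one of the summands the covector $(0,\theta,0)$ lies in $SS(p^*\cG'')$ at some point of $Fl\times B\times Y$ above \eqref{critical}. I deform at this point.

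Over $\Lambda$ the flag in $M'$ is a chain of free modules between $\phi\Lambda^r$ and $\Lambda^r$. Choosing bases independent of $s$ gives a factorization $\phi=\phi_1\cdots\phi_l$ in $M_r(\Lambda)$. Fix $i$ and $\eta\in M_r(k[t])$, and require $\eta(x)=0$ if $N(x)=0$. Put
\begin{equation*}
\phi^s=\phi_1\cdots(\phi_i+s\eta)\cdots\phi_l.
\end{equation*}
Factor $c\,\phi^{-1}\phi^s=\beta\delta$ by Lemma \ref{division}, and define
\begin{equation*}
\phi'=\phi\beta/c=\phi^s\delta^{-1}.
\end{equation*}
By \eqref{glue} it lies in $R_{\leq n}\otimes O$. The factorization of $\phi^s$ gives a flag in $M'(\phi')$.

For each root $\nu$ of $N$ one has $\phi'(\nu)=\phi(\nu)h_\nu$, where $h_\nu=\beta(\nu)/c(\nu)$ if $\nu\neq x$, and $h_\nu=\delta(x)^{-1}$ if $\nu=x$. The second case uses $\eta(x)=0$. Put $z'=z$, $g'_\nu=g_\nu h_\nu$ and $y'_\nu=h_\nu^{-1}y_\nu$. At $s=0$ one has $\beta=c$ and $\delta=1$, so this is a deformation. It keeps the condition on $y$. It keeps $X^\circ$, since the $h_\nu$ are invertible and $\det\phi'$ is $c''$ times a distinguished polynomial of the same degree as $c$. It does not change $M''$, since $\beta/c$ is invertible modulo $c''$. So it preserves $p^*\cG''$.

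Put $\xi=\dot\beta/(t-x)^\mu$. Then $\phi^{-1}\dot\phi^s=\xi+\dot\delta$. One has $\dot g_\nu=\xi(\nu)$ for $\nu\neq x$, and $\dot g_x=-\dot\delta(x)$ if $N(x)=0$. Lemmas \ref{deform} and \ref{residue} give, in both cases,
\begin{equation*}
0=\Res_{t=x}\tr\big(H(\xi+\dot\delta)\big)\frac{dt}t=\Res_{t=x}\tr\big(\Phi_{i+1}H\Phi_i^{-1}\eta\big)\frac{dt}t,
\end{equation*}
where $\Phi_i=\phi_i\cdots\phi_l$ and $\Phi_{l+1}=1$.

Let $\widetilde H=H$ if $N(x)\neq0$, and $\widetilde H=(t-x)H$ otherwise. As $\eta$ varies, the last equation says that $\Phi_{i+1}\widetilde H\Phi_i^{-1}$ is regular at $x$. Multiply these matrices for $i=l,\dots,1$. One finds that $\widetilde H^l\phi^{-1}\in k(w)$ is regular at $x$ as a matrix, hence integral over $k[t]_{(t-x)}$, hence regular at $P$. So $\widetilde H$ vanishes at $P$. If $x\in I$, then $\widetilde H$ is a unit at $Q_x$, so $P\neq Q_x$. $\square$

\subsection{Proof of Proposition \ref{finite}}
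There are finitely many choices for $I$ and $(Q_\nu)_{\nu\in I}$, so fix them. The function $H$ has at most $|I|-1$ zeros in $k$. By Proposition \ref{roots}, up to a scalar
\begin{equation*}
\phi=\phi_0(w)\prod_{i=1}^{h}(w-P_i)^{m_i},\qquad h<|I|,\quad m_i\geq1,
\end{equation*}
where $\phi_0$ is monic, has all its roots above the zeros of $tN$, and vanishes at no $Q_\nu$. There are finitely many choices for $\phi_0$, $h$ and the $m_i$, so fix these too.

Let the $P_i$ vary over $\mathbb{P}^1$, reading $w-\infty$ as $1$. Let $Z\subset(\mathbb{P}^1)^h$ be the closed set where the product takes the same value at all $Q_\nu$, $\nu\in I$. By Proposition \ref{commute} our tuple lies in $Z$, and it determines $[\phi:z]$.

Fix $\nu_0\in I$. If a point of $Z$ had a coordinate equal to $Q_{\nu_0}$, the product would vanish at every $Q_\nu$. This needs $|I|$ distinct coordinates, and there are only $h<|I|$. So the complete variety $Z$ lies in the affine variety $(\mathbb{P}^1\setminus\{Q_{\nu_0}\})^h$. Therefore it is finite. $\square$

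\section{The cohomological side}
\subsection{Power sums}
The following standard remark will be used more than once.
\begin{lemma}\label{powersum}
Let $S_e=\sum_in_i\alpha_i^e$ be a finite sum with $n_i,\alpha_i\in\mathbb{C}$. Suppose that $S_e=O(E^e)$ for $e\equiv1\pmod{e_1}$. Then the terms with $|\alpha_i|>E$ sum to zero for each such $e$. In particular $|S_1|\leq E\sum|n_i|$.
\end{lemma}
The rational function $\sum_{h\geq0}S_{1+he_1}T^h=\sum_in_i\alpha_i/(1-\alpha_i^{e_1}T)$ has no pole in $|T|<E^{-e_1}$. So the partial fractions with poles there cancel. $\square$

\subsection{From the mean square to one point}
The next statement does not depend on the particular spaces above.
\begin{proposition}\label{pointwise}
Over $\F_q$, let $X$ be smooth and projective, let $B$ be smooth and geometrically connected of dimension $b$, and let $o\in B(\F_q)$. Let $\cG$ be a complex on $X\times B$ which is mixed of weights $\leq0$. Let $\cK=Rf_*\cG$, where $f$ is the projection to $B$, and let $K_e$ be the trace function of $\cK$ over $\F_{q^e}$. Let $W\subset T_o^*B_k$ be a subspace of dimension $j$. Assume:
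\begin{enumerate}
\item $\cG\in\pD^{\leq m}$;
\item the stalks of $\cG$ along $X\times\{o\}$ lie in degrees $\leq m-j$;
\item the set $\Sigma$ of $x\in X(k)$ such that $SS(\cG)$ contains some $(0,\theta)$ at $(x,o)$, with $0\neq\theta\in W$, is finite;
\item for some polynomial $c$, one has $\sum_{g\in B(\F_{q^e})}|K_e(g)-c(q^e)|^2=O(q^{em})$ for $e\equiv1\pmod{e_0}$.
\end{enumerate}
Then there is a multiple $e_1$ of $e_0$ such that
\begin{equation*}
K_e(o)-c(q^e)=O(q^{e(m-j+1)/2})\qquad\text{for }e\equiv1\pmod{e_1}.
\end{equation*}
\end{proposition}
Put $\cK'={}^p\tau_{\leq m}\cK$ and $\cK''={}^p\tau_{>m}\cK$. I use the theory of weights in \cite{De} and \cite[Chapter 5]{BBD}, and the perverse exactness of nearby cycles $R\Psi$ and of shifted vanishing cycles $R\Phi[-1]$ \cite[Section 4]{Il}.

\emph{The singular support of $\cK''$.} Let $C\subset T^*B_k$ consist of the zero section and of the covectors $(g,\theta)$ such that $(0,\theta)\in SS(\cG)$ at $(x,g)$ for infinitely many $x$. Since $X$ is proper, $C$ is a closed cone.

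Let $\lambda$ be a function on an open set $B'\subset B_k$ whose differential avoids $C$. By (S1), the vanishing cycles of $\cG$ for $\lambda\circ f$ are supported on a closed subset of $X\times B'$ which is finite over $B'$. Direct image along a finite map is perverse exact. So by (1) and proper base change, $R\Phi_\lambda(\cK)[-1]\in\pD^{\leq m}$ on every fiber of $\lambda$. This means that $R\Phi_\lambda(\cK'')=0$. By (S2) and (S3), $\cK''$ and all its constituents have singular support in $C$.

\emph{The stalks at $o$.} Choose a smooth map $\varpi$ from a neighbourhood of $o$ in $B_k$ to $\mathbb{A}^j$, with $\varpi(o)=0$ and $\varpi^*T_0^*\mathbb{A}^j=W$ at $o$. By (3), $C\cap W=0$. So $\varpi$ is universally locally acyclic near $o$ for $\cK''$ and for its constituents. Likewise $\varpi\circ f$ is universally locally acyclic for $\cG$ near $(x,o)$ when $x\notin\Sigma$.

A complex in $\pD^{\leq i}$ restricts to one in $\pD^{\leq i-j}$ on the fibers over a dense open subset of $\mathbb{A}^j$, by counting dimensions of supports. Choose a line through $0$ which meets such an open subset for $\cG$, for $\cK'$ and for each constituent of $\cK''$. Base change to this line and take nearby cycles at $0$. Then the stalks of $R\Psi\cG$ and $R\Psi\cK'$ lie in degrees $\leq m-j$. For a simple perverse constituent $\mathcal Q$ of $\cK''$,
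\begin{equation}\label{stalkQ}
\mathcal Q_o=(R\Psi\mathcal Q)_o\quad\text{lies in degrees }\leq-j.
\end{equation}
The restriction of $R\Phi\cG$ to $X\times\{o\}$ is supported on the finite set $\Sigma$. By (2) it lies in degrees $\leq m-j$. Its cohomology is $(R\Phi\cK)_o$, which equals $(R\Phi\cK')_o$. The triangle $\cK'_o\to(R\Psi\cK')_o\to(R\Phi\cK')_o$ now shows that
\begin{equation}\label{stalkK}
\cK'_o\quad\text{lies in degrees }\leq m-j+1.
\end{equation}

\emph{The weights.} The perverse sheaf ${}^pH^i\cK$ has weights $\leq i$. So $\cK'$ has weights $\leq0$, and by \eqref{stalkK} it contributes $O(q^{e(m-j+1)/2})$ to $K_e(o)$. By \eqref{stalkQ}, the simple constituents of $\cK''$ over $\F_q$ of weight $\leq m$ contribute $O(q^{e(m-j)/2})$.

Let $K_e^+$ be the signed sum of the trace functions of the remaining constituents. They are exactly the constituents of $\cK$ of weight $>m$. Let $c^+$ be the sum of the terms of $c$ of degree $>(m-b)/2$. Since $j\leq b$, it is enough to show that $K_e^+=c^+(q^e)$ along a progression.

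The trace function of a perverse sheaf of weights $\leq m$ has sum of squares $O(q^{em})$. So (4) gives
\begin{equation}\label{high}
\sum_g|K_e^+(g)-c^+(q^e)|^2=O(q^{em}).
\end{equation}
A simple perverse sheaf which is not geometrically simple is induced from a proper extension of $\F_q$. Its trace function vanishes when $e$ is prime to the degree of that extension. Choose $e_1$ divisible by $e_0$ and by all the degrees that occur. For $e\equiv1\pmod{e_1}$ one can then write
\begin{equation*}
K_e^+-c^+(q^e)=\sum_{\mathcal Q}S_{\mathcal Q,e}\,t_{\mathcal Q,e}.
\end{equation*}
Here the $t_{\mathcal Q,e}$ are trace functions of perverse sheaves of weight $0$ which are geometrically simple and geometrically distinct. Each $S_{\mathcal Q,e}$ is a power sum in numbers of absolute value $>q^{m/2}$. The Gram matrix of the $t_{\mathcal Q,e}$ tends to the identity as $e\to\infty$ \cite[Section 1.7]{Ka}. So \eqref{high} gives $S_{\mathcal Q,e}=O(q^{em/2})$, and Lemma \ref{powersum} gives $S_{\mathcal Q,e}=0$. $\square$

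\section{Conclusions}
\subsection{Cancellation over large extensions}
For $e\equiv1\pmod{rd}$, write $\langle\,\cdot\,\rangle_e$ for the average over the family attached to the same $N$ over $\F_{q^e}$.
\begin{proposition}\label{large}
Let $n=a_1+\dots+a_l\geq d$. There is a multiple $e_1$ of $rd$ such that, for $e\equiv1\pmod{e_1}$ and with constants independent of $e$,
\begin{equation*}
\langle A_{a_1}\cdots A_{a_l}\rangle_e=O\big(q^{e(n+r+1-d)/2}\big),\qquad\langle\Pi_n\rangle_e=O\big(q^{e(n/2+r-d/6)}\big).
\end{equation*}
\end{proposition}
Apply Proposition \ref{pointwise} to the complex of Section 3, with $o=1$ and with the space $W$ of Section 4. One has
\begin{equation*}
m-j=r(n+1)+(2r-3)d\geq(r-1)(n+2d),
\end{equation*}
because $n\geq d$. So Proposition \ref{amplitude} gives (1) and (2), and Proposition \ref{finite} gives (3). Take for $c$ the polynomial part of the rational function $\kappa$. Then $\kappa(q^e)-c(q^e)$ is bounded and $m\geq b$, so Proposition \ref{meansquare} gives (4). Substituting the conclusion into \eqref{atone} and dividing by the size of the family gives the first estimate.

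By Newton's identities, $\Psi_n$ is an integral combination of the products $A_{a_1}\cdots A_{a_l}$ with $\sum a_i=n$. Take a common $e_1$ for all of them. The second estimate then follows from the first and Lemma \ref{powers}. $\square$

\subsection{Back to the fixed constant field}
Nothing has been said about the constants in Proposition \ref{large}. They can be recovered from Bombieri's bound \cite{Bo}: if an affine variety over $\F_q$ is defined by $s$ equations of degree $\leq\delta$ in $v$ variables, its zeta function has at most $(4\delta+9)^{v+s}$ zeros and poles, counted with multiplicity.
\begin{proposition}\label{fixed}
There is a constant $C$, depending only on $r$, such that $|\langle\Pi_n\rangle|\leq C^nq^{n/2+r-d/6}$ for $n\geq d$.
\end{proposition}
Take the trace of the prime part of $\cT_n$ and remove the constant function. This gives
\begin{equation}\label{count}
(q^r-1)\,q^{n(r-1)/2}\sum_{\pi\in\cF}\Pi_n(\pi)=n\sum_\phi\Big(\#\{u\in(A/N)^r:\phi u=u\}-2\Big).
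\end{equation}
Here $\phi$ runs over the elements with $\Nrd\phi=\lambda h$, where $\lambda\in\F_q^\times$ and $h\neq N$ is a monic prime of degree $n$. I express the condition on $h$ by quadratic equations.

A monic $h$ of degree $n$ is squarefree and prime to $N$ exactly when $xh+yNh'=1$ has a solution with $\deg y<n$. The solution is then unique. For squarefree $h$, the sum $\sum_{h=h_1h_2}\mu(h_1)\deg h_2$ over monic factorizations is $n$ if $h$ is prime and $0$ otherwise. Here $\mu$ is the M\"obius function.

Let $\deg h_1=a\geq1$. Let $n_i$ be the number of polynomials $v$ of degree $<a$, prime to $h_1$, whose coefficient of $t^{a-1}$ is $i$. Then
\begin{equation*}
\mu(h_1)=n_0-n_1.
\end{equation*}
This follows by inclusion and exclusion, since that coefficient is equidistributed on the multiples of any proper divisor of $h_1$. Coprimality of $v$ and $h_1$ is again expressed by a B\'ezout equation with a unique solution.

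So the right hand side of \eqref{count} is an integral combination of point counts of affine varieties, with coefficients of total size $O(n^2)$. Each variety is defined by $O_r(n)$ equations of degree $\leq r$ in $O_r(n)$ variables. The same varieties serve over $\F_{q^e}$ for $e\equiv1\pmod{rd}$. By Bombieri's bound, the resulting sequence is a power sum $S_e=\sum n_i\alpha_i^e$ with $\sum|n_i|\leq\exp(O_r(n))$.

Proposition \ref{large} gives $S_e=O(E^e)$ for $e\equiv 1\pmod{e_1}$, where $E=q^{rn/2+rd+r-d/6}$. Lemma \ref{powersum} gives $|S_1|\leq\exp(O_r(n))E$, which is the claim. $\square$

\subsection{Proofs of the main theorems}
First consider Theorem \ref{traces}. For $n\geq d$ it follows from \eqref{explicit}, Lemma \ref{powers} and Proposition \ref{fixed}.

For $1\leq n<d$, apply Newton's identities to the operators $\cT_a$. One gets an operator which has trace zero by Lemma \ref{short}. Its eigenvalue on $f_\pi$ is $q^{n(r-1)/2}\Psi_n(\pi)$. By \eqref{constant}, its eigenvalue on constants lies between $0$ and $2q^{rn}$. Since $|\cF|\geq q^{r(d-1)}$, one gets
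\begin{equation*}
q^{-n/2}|\langle\Psi_n\rangle|\leq2q^{rn/2-r(d-1)}\leq2q^{-r(d-1)/2}.
\end{equation*}
Now use \eqref{explicit}. $\square$

Put $c_r=1/(12\log C_r)$. If $d\leq n\leq c_rd\log q$, then $C_r^n\leq q^{d/12}$, and Theorem \ref{traces} gives the bound $q^{r-d/12}$. Hence
\begin{equation}\label{sum}
\sum_{1\leq n\leq c_rd\log q}|\langle\tr\Theta_\pi^n\rangle|=O_{r,q}(1).
\end{equation}
By Poisson summation,
\begin{equation*}
\sum_{\gamma_\pi}\psi\Big(\frac{(d-2)\log q}{2\pi}\gamma_\pi\Big)=\frac1{d-2}\sum_{n\in\mathbb{Z}}\widehat\psi\Big(\frac n{d-2}\Big)\tr\Theta_\pi^n.
\end{equation*}
The term $n=0$ is $\widehat\psi(0)$. The other terms have average $O(1/d)$ by \eqref{sum} and complex conjugation. This proves Theorem \ref{density}. $\square$

Let $M=\lfloor c_r(d-2)\log q\rfloor+1$. The Fej\'er kernel is nonnegative and takes the value $M$ at the origin, so
\begin{equation*}
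M\ord_{s=1/2}L(s,\pi)\leq\sum_{|n|<M}\Big(1-\frac{|n|}M\Big)\tr\Theta_\pi^n.
\end{equation*}
By \eqref{sum} the right hand side has average $d-2+O_{r,q}(1)$. This proves Theorem \ref{nonvanishing}. $\square$

\subsection{Two further consequences}
The same argument evaluates the moments of $L^*(1/2,\pi)$, taken without absolute values. The error term saves a power of $q^d$ once $q$ is large in terms of $r$ and the order of the moment.
\begin{theorem}
There is a constant $C$, depending only on $r$, such that for all $l\geq1$,
\begin{equation*}
\big|\langle L^*(1/2,\pi)^l\rangle-1\big|\leq C^{ld}q^{(r+1-d)/2}.
\end{equation*}
\end{theorem}
Expand the power into at most $(rd+1)^l$ terms $q^{-n/2}A_{a_1}\cdots A_{a_l}$, where $n=\sum a_i$. The term $n=0$ is $1$. By Lemma \ref{short}, a term with $1\leq n<d$ has average at most $q^{-r(d-1)/2}$ in absolute value.

For $n\geq d$, argue as in Proposition \ref{fixed}, starting from
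\begin{equation*}
(q^r-1)^lq^{n(r-1)/2}\sum_\pi A_{a_1}\cdots A_{a_l}=\sum_{\phi_i\in R^\circ_{a_i}}\Big(\#\{u\in(A/N)^r:\phi_1\cdots\phi_lu=u\}-2\Big).
\end{equation*}
Introduce as variables the vectors $\phi_i\cdots\phi_lu$, the inverses of the $\Nrd\phi_i$ modulo $tN$, and the inverses of their leading coefficients. This gives $O_r(ld)$ equations of degree $\leq r+1$ in $O_r(ld)$ variables. Conclude by the first estimate of Proposition \ref{large} and Lemma \ref{powersum}. $\square$

\begin{remark}
Let $r=2$, and let $J$ be the $t$-new quotient of the Jacobian of the Drinfeld modular curve of level $\Gamma_1(N)\cap\Gamma_0(t)$. By Drinfeld \cite{Dr}, $\dim J=|\cF|$ and $L(s,J)=\prod_{\pi\in\cF}L(s-1/2,\pi)$. Over a function field the Mordell--Weil rank is at most the analytic rank \cite{Tate}. So Theorem \ref{nonvanishing} gives
\begin{equation*}
\operatorname{rank}J(F)\leq\Big(\frac1{c_2\log q}+O_q\Big(\frac1d\Big)\Big)\dim J.
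\end{equation*}
\end{remark}

\end{document}
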